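\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\wL}{\widetilde L}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\width}{wd}

\title{Retract Rational Invariant Fields\\ Which Stay Irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
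\noindent
We study how far a retract rational field of invariants over $\C$ can be from a rational field. Let $m$ be any positive integer.
Theorem 1. There are a finite solvable group $G$ and a faithful complex representation $V$ such that $\C(V)^G$ is retract $\C$-rational, while $\C(V)^G(t_1,\ldots,t_m)$ is not $\C$-rational.
Theorem 2. There are a metacyclic group $\Gamma$ and a $\Gamma$-lattice $M$ such that $K=\C(M)^\Gamma$ is retract $\C$-rational and has the following property: if $L$ is a rationally connected extension of $K$ of transcendence degree at most $m$ and $L=K'(t)$, then $K\subset K'$.
The lattices are ideals of cyclotomic fields. The proof combines an estimate for Newton polytopes with the boundedness of Fano varieties.
\end{abstract}

\section{Introduction}

A finitely generated extension $L$ of $\C$ is rational if it is purely transcendental. It is stably rational if $L(t_1,\ldots,t_m)$ is rational for some $m$. For a finite subgroup $G$ of $GL(V)$, the linear form of Noether's problem asks whether $\C(V)^G$ is rational. Saltman singled out a weaker property, which suffices for the applications to Galois theory.

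\begin{defn}[\cite{Sa3}]
The field $L$ is retract rational if it is the function field of an affine variety $U$ whose identity map factors through an open subset of an affine space.
\end{defn}

The field $\C(V)^G$ is retract rational exactly when $G$ has a generic Galois extension over $\C$, or equivalently a generic polynomial \cite{Sa1,Sa3,De}. Thus one would like to know how much is lost in passing from rationality to retract rationality.

Over $\Q$, the examples of Swan and Lenstra \cite{Sw,Le} separate the two notions by ideal classes of cyclotomic fields. Their argument needs the Galois group of the ground field. Over $\C$, the counter-examples of Saltman, Bogomolov and Peyre \cite{Sa2,Bo,Pe} come from unramified cohomology, so these fields are not even retract rational. The same ideal classes nevertheless appear in the known positive results over $\C$.

\begin{theorem}[Kang]\label{t1.2}
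{\rm (i) (\cite[Theorem 1.4]{Ka1}, \cite[Theorem 5.10]{Ka2})} Suppose that $G$ is an extension of a cyclic group of order $n$ by an abelian normal subgroup. Then $\C(V)^G$ is retract rational for every $V$. It is rational if $\Z[\zeta_n]$ has class number one.

{\rm (ii) (\cite[Theorem 6.6]{Ka2})} If the Sylow subgroups of a finite group $\Gamma$ are cyclic, then $\C(M)^\Gamma$ is retract rational for every $\Gamma$-lattice $M$.
\end{theorem}

See \cite{KZ} for more rationality results under hypotheses on ideal classes. It is natural to ask whether such hypotheses become unnecessary once a few variables are adjoined. We show that no fixed number of variables is enough.

\begin{theorem}\label{t1.3}
For every $m$ there are a finite group $G$, which is an extension of a metacyclic group by an abelian normal subgroup, and a faithful representation $V$ of prime degree with the following properties.

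{\rm (i)} $\C(V)^G$ is retract rational. Hence $G$ has a generic polynomial over $\C$.

{\rm (ii)} $\C(V)^G(t_1,\ldots,t_m)$ is not rational. More generally, $(V/G)\times Y$ is not rational for any variety $Y$ of dimension at most $m$.
\end{theorem}

This follows from a rigidity theorem. Call an extension $L/K$ rationally connected if $L$ is the function field of a geometrically rationally connected $K$-variety.

\begin{theorem}\label{t1.4}
For every $m$ there are a group $\Gamma$, whose order is a product of two distinct primes, and a $\Gamma$-lattice $M\ne0$ such that $K=\C(M)^\Gamma$ has the following property. Let $L/K$ be rationally connected of transcendence degree at most $m$. If $L=K'(t)$ with $\C\subset K'$ and $t$ transcendental over $K'$, then $K\subset K'$.
\end{theorem}

So, up to $m$ variables, this retract rational field behaves like the function field of a variety which is not uniruled. The groups depend on $m$. We do not prove that a single field $\C(V)^G$ is retract rational and not stably rational, and our method does not reach the regular representation (see the remark at the end of Section 6).

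Gong, Liang and Xu \cite{GLX} have recently found a complex sixfold which is retract rational and not stably rational, answering a question raised in \cite{Ka2}. It is a torus fibration over a surface, and the proof degenerates it in a family. A quotient $V/G$ has no parameters to vary. Irrationality after adjoining one variable was proved for certain threefolds in \cite{GX,CKPZ}. Rigidity of toric varieties with a group action is studied in \cite{CDK}.

Our proof belongs to the method of Noether and Fano (see \cite{IM}). For most ideals $M$ of a suitable kind, every $\Gamma$-stable lattice polytope other than a point is very large. If $L$ has a ruling which is not defined over $K$, the minimal model program breaks $L/K$ into a tower of Fano fibrations whose variation is measured by small polytopes. We show that each of these fibrations is birationally a product, and this gives a contradiction. The use of isogenies in Step 2 of Theorem \ref{t5.1} imitates generic vanishing on abelian varieties (see \cite{Ha,PS}). Step 1 there is close in spirit to Jiang's estimates for Fano fibrations over curves \cite{Ji}.

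The lattices are constructed in Section 2. Section 3 collects the results which we need from birational geometry. Section 4 treats Newton polytopes. The product theorem is proved in Section 5, and Theorems \ref{t1.3} and \ref{t1.4} are proved in Section 6.

\medskip
\noindent{\bf Standing notations.}
We let $\ell\ge5$ and $p$ be primes with $p\equiv1\pmod\ell$, and put $n=p-1$. The non-abelian group $\Gamma=C_p\rtimes C_\ell$ acts on $\Q(\zeta_p)$: the group $C_p$ acts through multiplication by roots of unity, and $C_\ell$ through field automorphisms. $M$ is a $\Gamma$-stable lattice of rank $n$ in $\Q(\zeta_p)$, and $N=\operatorname{Hom}(M,\Z)$. For a field $k$, the group ring $k[M]$ has basis $x^u$ $(u\in M)$ and quotient field $k(M)$, and $T_k=\Spec k[M]$. We put $K=\C(M)^\Gamma$ and fix a normal projective model $X$ of $K$. For pairs we follow \cite{KM}, except that $a(E;Y,\Delta)$ denotes the log discrepancy. A pair is $\epsilon$-lc if all log discrepancies are at least $\epsilon$. We always take $0<\epsilon\le1$.

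\section{Deep lattices}

\begin{defn}\label{d2.1}
Let $\Lambda$ be a positive integer. The lattice $M$ is called $\Lambda$-deep if $\ell\ge\Lambda$, $H^1(\Gamma,M)=0$, and
\[
\frac1p\sum_{\gamma\in C_p}|\pr{\gamma u}{v}|\ge\Lambda
\quad\text{for all non-zero } u\in M,\ v\in N .
\]
\end{defn}

\begin{theorem}\label{t2.2}
Fix $\Lambda$ and a prime $\ell\ge\max\{\Lambda,5\}$. For all large primes $p\equiv1\pmod\ell$ there is a $\Lambda$-deep lattice.
\end{theorem}

\begin{proof}
Put $\zeta=\zeta_p$ and $\mathcal O=\Z[\zeta]$. We take $M=\mathfrak a\mathcal O$, where $\mathfrak a$ is an ideal prime to $p$ of the field $\Q(\zeta)^{C_\ell}$.

Step 1. We have $H^1(\Gamma,M)\simeq(M_\R/M)^\Gamma=((1-\zeta)^{-1}M/M)^{C_\ell}$. The automorphism $\zeta\mapsto\zeta^a$ acts on $(1-\zeta)^{-1}M/M\simeq\Z/p\Z$ as $a^{-1}$. Hence $H^1(\Gamma,M)=0$.

Step 2. We count the classes of these ideals $M$. Since $\ell$ is odd, $\Q(\zeta)^{C_\ell}$ is imaginary and has $(p-1)/2\ell$ odd characters $\chi$. By the relative class number formula \cite[Theorem 4.17]{Wa}, its class number is at least $\prod_\chi(\sqrt p\,|L(1,\chi)|/2\pi)$. By Siegel's bound, each factor exceeds $p^{1/4}$ for large $p$. The classes which become principal in $\mathcal O$ embed in $H^1(C_\ell,\mathcal O^\times)$, which has order at most $\ell^p$. So the ideals $M$ represent at least $p^{(p-1)/8\ell}\ell^{-p}$ classes of $\mathcal O$.

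Step 3. Suppose that the inequality in Definition \ref{d2.1} fails for $u,v$. Write $v=\operatorname{Tr}(y\,\cdot)$, so that $yM$ is contained in the inverse different. The integers $c_i=\operatorname{Tr}(\zeta^iuy)$, $0\le i<p$, satisfy $\sum|c_i|\le\Lambda p$, and
\[
\alpha:=\sum_i c_i\zeta^{-i}=puy\ne0 .
\]
There are at most $2^p\binom{\Lambda p+p}{p}\le2^{(\Lambda+2)p}$ such numbers $\alpha$. The ideal $(\alpha)$ is the product of the integral ideals $uM^{-1}$ and $pyM$. Thus $M^{-1}$ is in the class of a divisor of $(\alpha)$.

For $p\ge\Lambda$ the norm of $\alpha$ is at most $p^{2p}$. Every prime ideal other than the principal ideal $(1-\zeta)$ has norm greater than $p$. So $(\alpha)$ has at most $2p$ such prime factors, counted with multiplicity, and its divisors lie in at most $4^p$ classes.

Altogether at most $2^{(\Lambda+4)p}$ classes are excluded. For large $p$ this is less than the number found in Step 2.
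\end{proof}

For $u\in M_\R$ and $v\in N$ put $h(u,v)=\max_{\gamma\in C_p}(-\pr{\gamma u}{v})$. This function is convex in $u$. Since $\sum_{\gamma\in C_p}\gamma u=0$, we have
\begin{equation}\label{e2.1}
h(u,v)\ge\frac1{2p}\sum_{\gamma\in C_p}|\pr{\gamma u}{v}|,
\qquad h(u,v)+h(u,-v)\ge|\pr uv| .
\end{equation}

\section{Results from birational geometry}

Let $L$ be a function field over $\C$. A $\Q$-function is an element of $L^\times\otimes\Q$. A $\Q$-form is the formal product of a $\Q$-function and a non-zero rational differential form of top degree. If the $\sigma_i$ are $\Q$-forms and the $y_i$ are rational numbers with sum $1$, then $\prod\sigma_i^{y_i}$ is a $\Q$-form.

By a valuation we mean a divisorial valuation with value group $\Z$. Put $A_\sigma(E)=1+\ord_E\sigma$. We extend $A_\sigma$ to multiples of valuations by homogeneity, and give it the value $0$ on the trivial valuation. If $E$ is a valuation of a finite extension of $L$, then $A_\sigma(E)=A_\sigma(E|_L)$. For a pair $(Y,\Delta)$ with function field $L$,
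\begin{equation}\label{e3.1}
A_\sigma(E)=a(E;Y,\Delta)+\ord_E(\dv_Y\sigma+\Delta).
\end{equation}
For a valuation $\nu$ of a subfield $L_0$ of $L$, define
\[
\sigma(\nu)=\inf\{A_\sigma(E)/\mu:\ E|_{L_0}=\mu\nu,\ \mu>0\}.
\]

\begin{theorem}[Birkar, Cascini, Hacon and McKernan \cite{BCHM}]\label{t3.1}
Let $S$ be smooth and projective, and let $S\to X$ be surjective with rationally connected general fibres of positive dimension. Let $\Delta$ be a big $\Q$-divisor such that $(S,\Delta)$ is klt and $K_S+\Delta$ is pseudo-effective on the generic fibre. Then there are a rational number $0<t\le1$, a birational contraction $S\dashrightarrow Y$ over $X$, and a contraction $g:Y\to Z$ over $X$ with $\dim Z<\dim Y$, such that

{\rm (i)} $-K_Y$ is ample over $Z$, and $K_Y+t\Delta_Y\sim_\Q g^*D$ with $D$ ample over $X$;

{\rm (ii)} $a(E;Y,t\Delta_Y)\ge a(E;S,t\Delta)$ for all $E$.
\end{theorem}

\begin{proof}
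Let $t$ be the least real number for which $K_S+t\Delta$ is pseudo-effective over $X$. Then $0<t\le1$. By \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}, $(S,t\Delta)$ has a good minimal model $Y_1$ over $X$. Let $Y_1\to Z$ be its ample model. By the minimality of $t$ we have $\dim Z<\dim Y_1$. On a general fibre of $Y_1\to Z$, the divisor $K_{Y_1}+t\Delta_{Y_1}$ is numerically trivial and $\Delta_{Y_1}$ is big. Hence $t$ is rational. Let $Y$ be the canonical model of $(Y_1,t'\Delta_{Y_1})$ over $Z$, where $t'$ is slightly larger than $t$.
\end{proof}

\begin{theorem}[Ambro {\cite[Theorem 0.2]{Am}}]\label{t3.2}
Let $g:Y\to Z$ be a contraction of normal projective varieties, and let $\Delta$ be a $\Q$-divisor with $K_Y+\Delta\sim_\Q g^*D$. Assume that the generic fibre of $(Y,\Delta)$ is crepant birational to a klt pair with effective boundary. Then on every sufficiently high resolution $\pi:S'\to Z$ we may write $\pi^*D=K_{S'}+B+J$, where $J$ is nef and, for all valuations $\nu$ of $\C(Z)$,
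\[
a(\nu;S',B)=\inf\{a(E;Y,\Delta)/\mu:\ E|_{\C(Z)}=\mu\nu\}.
\]
\end{theorem}

\begin{theorem}[Birkar]\label{t3.3}
Given $d$ and $\epsilon$, there are positive integers $r,q$ and rational numbers $0<\theta\le1$, $0<\epsilon'\le1/2$ with the following properties.

{\rm (i) (\cite[Theorems 1.1 and 1.8]{Bi1})} Let $(W,\Delta)$ be a projective $\epsilon$-lc pair of dimension at most $d$, with $K_W+\Delta\sim_\Q0$ and $-K_W$ ample. Then $-rK_W$ is very ample, the ideal of $W$ in this embedding is generated by quadrics, and $h^0(-2rK_W)\le q$. Moreover $(W,\Delta+\theta D)$ is klt for every effective $D\sim_\Q-K_W$.

{\rm (ii) (\cite[Theorem 1.1]{Bi2})} In Theorem \ref{t3.2}, assume that $\Delta\ge0$, that $\dim Y-\dim Z\le d$, and that $-K_Y$ is big over $Z$. If $(Y,\Delta)$ is $\epsilon$-lc over an open subset of $Z$, then the coefficients of $B$ over this subset are at most $1-\epsilon'$.
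\end{theorem}

By base change, Theorems \ref{t3.2} and \ref{t3.3} apply to geometrically integral varieties over any field of characteristic zero.

\section{Newton polytopes}

Let $L$ be a function field in which $K$ is algebraically closed. Then $\wL=L\otimes_K\C(M)$ is a Galois field extension of $L$ with group $\Gamma$. For a valuation $E$ of $\wL$, let $e(E)$ be its ramification index over $L$, and define $v(E)\in N$ by $\pr u{v(E)}=\ord_Ex^u$.

\begin{defn}
A coefficient field for $L$ is a $\Gamma$-stable subfield $k$ of $\wL$, containing $\C$, such that $C_p$ acts trivially on $k$ and $\wL=k(M)$. Here the $x^u$ are required to be linearly independent over $k$.
\end{defn}

In this section we fix a coefficient field $k$. Let $\omega_k$ be a non-zero top form of $k$, and let $\omega_T$ be a non-zero invariant top form on $T_\C$. The number
\[
b(E)=A_{\omega_T\wedge\omega_k}(E)-A_{\omega_k}(E|_k)
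\]
does not depend on these choices. Let $E^\circ$ be the Gauss extension of $E|_k$, so that $\ord_{E^\circ}\sum c_ux^u=\min\ord_Ec_u$. It is trivial on $\C(M)$. A primitive vector $v\in N$ is identified with the valuation $\ord_v\sum c_ux^u=\min\{\pr uv:c_u\ne0\}$. Note that $b(v)=0$.

A $\Q$-polynomial is a $\Q$-function $F$ with a positive power in $k[M]$. It has a Newton polytope $P(F)\subset M_\R$. Every effective $\Q$-divisor on $T_k$ has a $\Q$-polynomial as an equation. If the divisor is $C_p$-invariant, we choose a $C_p$-invariant equation, by taking the geometric mean of the conjugates.

For a symmetric compact convex set $\cB\subset M_\R$, define its size by
\[
s(\cB)=\max\{s\ge0:\ su\in\cB\text{ for some non-zero }u\in M\}.
\]
Put $s(F)=s(P(F)-P(F))$. This is a rational number, and $s(F^y)=y\,s(F)$ for $y>0$. If $F$ divides $F'$, then $s(F)\le s(F')$. The equation of a prime divisor has size at least $1$.

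\begin{lemma}\label{l4.2}
Let $E$ be a valuation of $\wL$.

{\rm (i)} $b(E)$ is a non-negative integer. Suppose that $v(E)=0$. If $b(E)=0$, then $E=E^\circ$. If $b(E)=1$ and $E|_k$ is trivial, then $E$ is a prime divisor of $T_k$.

{\rm (ii)} If $0\ne F=\sum c_ux^u\in k[M]$, then $\ord_EF\le\min_u\ord_E(c_ux^u)+s(F)\,b(E)$.

{\rm (iii)} If $e(E)>1$, then $b(E)\ge2e(E)$.
\end{lemma}

\begin{proof}
Step 1. Let $F$ be a non-zero Laurent polynomial on any split torus $T$ in characteristic zero. Let $s>0$ be rational with $s\ge s(F)$. We claim that $(T,s^{-1}\dv F)$ is log canonical.

Reduce to positive characteristic and extend to an algebraically closed field. Let $Q$ be a power of the characteristic and put $a=\lfloor(Q-1)/s\rfloor$. Since $s(F^a)<Q$, no two exponents of $F^a$ are congruent modulo $Q$. So $F^a$ is not in the ideal $(x_i^Q-c_i^Q)_i$ for any point $(c_i)$ of $T$. By Fedder's criterion the pair is $F$-pure, and the claim follows from \cite[Section 3]{HW}.

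Step 2. We prove (i) and (ii). In (ii) we may assume that $F$ is not a monomial. If $E|_k$ is trivial and $v(E)=0$, then $b(E)$ is the log discrepancy of $E$ over $T_k$, and Step 1 applies.

Otherwise let $R$ be the valuation ring of $E|_k$ and $\kappa$ its residue field. Let $M^+$ be the multiplicative group generated by the $x^u$ and, if $R\ne k$, a uniformizer $\pi$ of $R$. Let $M_0$ be the kernel of $\ord_E$ on $M^+$, and write $M^+=M_0\times y^\Z$ with $\ord_Ey>0$. Put $U=\Spec R[M_0,y]$, the ring being taken inside $\wL$. Its only relation, present when $R\ne k$, expresses $\pi$ as a positive power of $y$ times an element of $M_0$. Thus $D=\{y=0\}$ is the torus $\Spec\kappa[M_0]$, and $U$ is regular along $D$. The centre of $E$ lies on $D$.

Choose $\omega_k$ with $A_{\omega_k}(E|_k)=0$. Then $\omega_T\wedge\omega_k$ generates $K_U+D$ along $D$. Hence $b(E)=a(E;U,D)$. This is a non-negative integer, and it vanishes only for $E=D$. If $v(E)=0$, then $D$ is the Gauss valuation. This gives (i).

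Write $F=y^jF'$ with $j\ord_Ey=\min_u\ord_E(c_ux^u)$. Then $F'$ is regular on $U$, and $F'|_D$ is a non-zero Laurent polynomial. The projection $M_0\to M$ is injective, and it sends differences of exponents of $F'|_D$ to differences of exponents of $F$. So $s(F'|_D)\le s(F)$. By Step 1 and inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(U,D+s(F)^{-1}\dv F')$ is log canonical near $D$. This gives (ii).

Step 3. If $e=e(E)>1$, the inertia group is cyclic of prime order $e\ge5$. Let $\gamma$ be a generator, and let $\mathfrak m$ be the maximal ideal of the completed valuation ring. Then $\gamma$ acts on $\mathfrak m^i/\mathfrak m^{i+1}$ as $\xi^i$, where $\xi$ is a primitive $e$-th root of unity. For $u\in e(\gamma-1)M$ we have $x^u\equiv1\pmod{\mathfrak m}$. So $u\mapsto\log x^u$ extends to an equivariant linear map $(\gamma-1)M_\C\to\mathfrak m$.

Each $\xi^j$ with $1\le j<e$ is an eigenvalue of $\gamma$ on $(\gamma-1)M_\C$. The image $y_j$ of a corresponding eigenvector lies in $\mathfrak m^j$. Choose $\omega_k$ as in Step 2. Then $\omega_T\wedge\omega_k$ is the product of $dy_1\wedge\cdots\wedge dy_{e-1}$ and a form with at most a logarithmic pole along $E$. Hence $b(E)\ge e(e-1)/2\ge2e$.
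\end{proof}

In particular, the prime divisors of $T_k$ and the valuations $v$ are unramified over $L$.

\begin{lemma}\label{l4.3}
Let $F$ be a $C_p$-invariant $\Q$-polynomial.

{\rm (i)} For every rational point $u$ of $P(F)$ there is $c_u\in k^\times\otimes\Q$ such that, for all $E$,
\[
\ord_E(c_u/F)\ge h(u,v(E))-s(F)\,b(E).
\]

{\rm (ii)} $\ord_EF\le\ord_{E^\circ}F+s(F)\,b(E)$ for all $E$.
\end{lemma}

\begin{proof}
Passing to a power, we may assume that $F=\sum c_ux^u$ is an invariant element of $k[M]$. Since $C_p$ acts trivially on $k$, we have $c_{\gamma u}=c_u$ for $\gamma\in C_p$. So Lemma \ref{l4.2}(ii) gives (i) whenever $u$ is an exponent of $F$. This implies (ii), since $h\ge0$. For the other points $u$, take weighted geometric means of the coefficients and use the convexity of $h$.
\end{proof}

The next lemma is where the inequality in Definition \ref{d2.1} is used.

\begin{lemma}\label{l4.4}
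Let $M$ be $\Lambda$-deep with $\Lambda\ge16/\epsilon$. Let $(Y,\Delta)$ be a projective klt pair over $X$ with function field $L$. Assume that, on the generic fibre over $X$, the pair is $\epsilon$-lc and $K_Y+\Delta$ is $\Q$-linearly equivalent to an effective divisor. For a valuation $E$ of $\wL$, let $a(E)$ be the log discrepancy of the valuation of $L$ below $E$. Let $F_0$ be the equation of $\sum\max\{0,1-a(D)\}D$, where $D$ runs over the prime divisors of $T_k$. Let $F_1$ be a $C_p$-invariant $\Q$-polynomial.

If $s(F_0)\le\epsilon/4$ and $s(F_1)\ge4/\Lambda$, then there is a $\Q$-form $\Xi$ of $\wL$ such that
\begin{align*}
A_\Xi(D)&\ge\min\{1,a(D)\}-\ord_DF_1&&\text{for prime divisors $D$ of $T_k$},\\
A_\Xi(E)&\ge e(E)\min\{1,a(E)\}&&\text{for all other valuations $E$}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{e3.1} there is a $\Q$-form $\xi$ with $A_\xi(E)\ge a(E)\ge\epsilon$ for all $E$ trivial on $\C(M)$. This is preserved when $\xi$ is multiplied by a non-zero element of $\C[M]$. So we may assume that $\xi=(F/F_0)\,\omega_T\wedge\omega_k$ with a $\Q$-polynomial $F$. Suppose $F^i\in k[M]$, and let $c$ be the $i$-th root of a non-zero coefficient of $F^i$. Put $\Xi_0=(c/F_0)\,\omega_T\wedge\omega_k$. Then $A_{\Xi_0}(E^\circ)\ge A_\xi(E^\circ)$. By Lemma \ref{l4.3}(ii),
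\[
A_{\Xi_0}(E)\ge A_\xi(E^\circ)+(1-\epsilon/4)\,b(E).
\]

Choose rational points $u,u'\in P(F_1)$ with $u-u'=s(F_1)u_0$ and $0\ne u_0\in M$. By \eqref{e2.1}, we have $h(u,v)+h(u',v)\ge s(F_1)\Lambda/2$ for all non-zero $v\in N$. Put $y=4/(\Lambda s(F_1))\le1$. Take $c_u,c_{u'}$ for $F_1$ as in Lemma \ref{l4.3}, and define
\[
\Xi=\Xi_0\cdot(c_uc_{u'})^{y/2}F_1^{-y}.
\]
The inequality for prime divisors of $T_k$ is clear. For every $E$,
\[
A_\Xi(E)\ge A_\xi(E^\circ)+(1-\epsilon/2)\,b(E)+
\begin{cases}1&\text{if }v(E)\ne0,\\0&\text{if }v(E)=0.\end{cases}
\]
All three terms are non-negative. If $e(E)>1$, apply Lemma \ref{l4.2}(iii). It remains to treat the case $e(E)=1$, $v(E)=0$, where we use Lemma \ref{l4.2}(i). If $b(E)=0$, then $E=E^\circ$ and the first term is at least $a(E)$. If $b(E)\ge1$ and $E|_k$ is non-trivial, the sum is at least $\epsilon+1-\epsilon/2$. If $E|_k$ is trivial and $E$ is not a divisor of $T_k$, then $b(E)\ge2$ and the sum is at least $1$.
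\end{proof}

\begin{remark}
Let $\Delta$ be a $\Q$-divisor on a normal projective model $Y$ of $L$. Suppose that $A_\Xi(E)\ge e(E)(1-\ord_D\Delta)$ whenever $E$ lies over a prime divisor $D$ of $Y$. The geometric mean of the $\Gamma$-conjugates of $\Xi$ is then a $\Q$-form of $L$ with divisor at least $-\Delta$. Hence $K_Y+\Delta$ is $\Q$-linearly equivalent to an effective divisor.
\end{remark}

\section{A product theorem}

In this section $(Y,\Delta)$ is a projective klt pair over $X$, and $K$ is algebraically closed in $L=\C(Y)$. We are given a contraction $g:Y\to Z$ over $X$ with $1\le\dim Y-\dim Z\le d$, and a coefficient field $k$ for $\C(Z)$. Let $W$ be the generic fibre of $g$, extended to $k(M)$. Its function field is $\wL$. We assume that

(a) $(W,\Delta_W)$ is $\epsilon$-lc and $-K_W$ is ample;

(b) every prime divisor of $T_k$ lies over a prime divisor of $Z$.

Let $\cD$ be the set of valuations of $\wL$ which lie over prime divisors of $Y$, and whose restriction to $k(M)$ is trivial or a multiple of a prime divisor of $T_k$. They are unramified over $L$, since the inertia group of a valuation is contained in that of its restriction. By (b), each prime divisor of $T_k$ lies below a member of $\cD$. For $E\in\cD$, let $\delta(E)$ be the corresponding coefficient of $\Delta$. We assume further that we are given

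(c) a $\Gamma$-invariant $\Q$-form $\eta$ of $\wL$ with $\ord_E\eta=-\delta(E)$ for all $E\in\cD$;

(d) a $\Gamma$-stable symmetric compact convex neighbourhood $\cB$ of $0$ in $M_\R$ such that $\eta(v)+\eta(-v)\le\|v\|$ for all primitive $v\in N$, where $\|v\|=\max_{u\in\cB}\pr uv$.

\begin{theorem}\label{t5.1}
There is a constant $c=c(d,\epsilon)$ with the following property. Suppose that $\ell>c$, $H^1(\Gamma,M)=0$ and $s(\cB)<1/c$. Then $W\simeq W_0\times_kk(M)$ for a $k$-variety $W_0$, and $k_1=k(W_0)$ is a coefficient field for $L$. Moreover, the equation $\Phi$ of the divisor which $\Delta_W$ defines on $T_{k_1}$ satisfies $P(\Phi)\subset c\,\cB$.
\end{theorem}

\begin{proof}
By (c) we have $K_W+\Delta_W\sim_\Q0$. Take $r,q,\theta$ from Theorem \ref{t3.3}, and an integer $\lambda\ge r/\theta$. All constants below depend only on $d$ and $\epsilon$, and $c$ is chosen large compared with them. The letter $v$ denotes a primitive vector of $N$.

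\medskip
Step 1. Put $c_0=1+1/\theta$. Let $\sigma$ be a $\Q$-form with $\ord_E\sigma\ge-2\delta(E)$ for all $E\in\cD$. We claim that
\begin{equation}\label{e5.1}
\sigma(v)+\sigma(-v)\le c_0\|v\|.
\end{equation}

Put $\tau=\eta^{1+\theta}\sigma^{-\theta}$. Then $\ord_E\tau\le0$ for $E\in\cD$. Hence $\tau(\nu)\le1$ for every prime divisor $\nu$ of $T_k$. On $W$ we have $-\dv\tau=(1-\theta)\Delta_W+\theta D$, where $D=\dv\sigma+2\Delta_W$ is effective and $D\sim_\Q-K_W$. So $(W,-\dv\tau)$ is klt by Theorem \ref{t3.3}(i).

Write $k(M)=k_v(z)$, where $k_v=k(M\cap v^\perp)$ and $z$ is a monomial with $\ord_vz=1$. The points $0,\infty$ of $\PP^1_{k_v}$ are the valuations $\pm v$, and the other closed points are prime divisors of $T_k$. Apply Theorem \ref{t3.2} to a model of $\wL$ over $\PP^1_{k_v}$, with boundary $-\dv\tau$. Since $J$ is nef, we get $\sum_\nu(1-\tau(\nu))\deg\nu\le2$. Therefore $\tau(v)+\tau(-v)\ge0$. Finally $(1+\theta)\eta(\pm v)\ge\tau(\pm v)+\theta\sigma(\pm v)$, and \eqref{e5.1} follows from (d).

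\medskip
Step 2. Fix a top form $\omega$ of $L$ and take $K_Y=\dv\omega$. For $j=1,2$ define a $\Gamma$-stable $k[M]$-module
\[
\cH_j=\{\varphi\in\wL:\ \ord_E\varphi\ge jr\ord_E\omega\text{ for all }E\in\cD\}.
\]
It spans $H^0(W,-jrK_W)$ over $k(M)$. For $0\ne\varphi\in\cH_j$ put
\[
\sigma_*=\eta\,(\eta/\omega)^{r/\lambda},\qquad
\sigma_\varphi=\sigma_*\,\varphi^{1/j\lambda},\qquad
o_v(\varphi)=j\lambda\,\sigma_\varphi(v),
\]
and put $o_v(0)=\infty$. Then $\ord_E\sigma_\varphi\ge-(1+r/\lambda)\delta(E)$ for $E\in\cD$. By Step 1,
\begin{equation}\label{e5.2}
o_v(\varphi)+o_{-v}(\varphi)\le c_1\|v\|\quad(\varphi\ne0),\qquad c_1=2\lambda c_0 .
\end{equation}
The same formula defines $o_v$ on $H^0(W,-jrK_W)$. It satisfies the ultrametric inequality, and $o_v(a\varphi)=\ord_va+o_v(\varphi)$ for $a\in k(M)$. Also $o_{\gamma v}(\gamma\varphi)=o_v(\varphi)$ for $\gamma\in\Gamma$. If $\varphi,\varphi'\in\cH_1$, their product in $\cH_2$ satisfies $o_v(\varphi\varphi')\ge o_v(\varphi)+o_v(\varphi')$.

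We claim that $H^0(W,-rK_W)$ is spanned by elements $\varphi\in\cH_1$ for which there is $u\in M_\Q$ with
\begin{equation}\label{e5.3}
o_v(\varphi)\ge\pr uv-\|v\|\quad\text{for all }v.
\end{equation}

Let $x_1,\ldots,x_n$ be the monomials of a basis of $M$. For a large integer $i$, adjoin their $i$-th roots to $\wL$. The resulting field $L_i$ is unramified over $\cD$. Let $U$ be a smooth projective model of $L_i$ over $k$, with a morphism $f:U\to\PP^n_k$ given by these roots. Let $H$ be $n+1$ times the hyperplane at infinity. We choose $U$ so that its generic fibre maps to $W$, all valuations over $\cD$ are divisors on $U$, and the divisors below have simple normal crossing support.

Define an integral divisor $G$ on $U$ as follows. Its coefficient at $E$ is
\[
\lceil\lambda\ord_E(\dv\sigma_*+f^*H)\rceil
\]
if $E$ does not dominate $\PP^n_k$. Otherwise it is the maximum of this number and $\ord_E(-rK_W)$. Write $G=\lambda(\dv\sigma_*+\Theta+f^*H)$. Then $\Theta\ge0$. Each coefficient of $\Theta$ is less than $1/\lambda$ or equal to $1-a(E;W,(1+r/\lambda)\Delta_W)$, so it is less than $1$. By \cite[Variant 1.6]{PS}, a Cartier divisor of the form $\lambda(K_U+\Theta+f^*H)$, with $(U,\Theta)$ log canonical, has globally generated direct image on $\PP^n_k$. So the global sections of $G$ span a space containing $H^0(W,-rK_W)$.

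For $E$ over $\cD$, the coefficient of $G$ is at most $-r\ord_E\omega$. Thus each global section $\psi$ satisfies
\[
\ord_E\psi\ge r\ord_E\omega\quad\text{for $E$ over $\cD$}.
\]
By \eqref{e3.1}, we also have $\lambda A_{\sigma_*}(E)+\ord_E\psi\ge-\lambda\ord_Ef^*H$ for all $E$ trivial on $k$. If $E|_{k(M)}=\mu v$, then $\ord_Ef^*H\le\mu(n+1)\max_j|\ord_vx_j|/i$. For large $i$ we get
\[
\lambda A_{\sigma_*}(E)+\ord_E\psi\ge-\mu\|v\|\quad\text{whenever }E|_{k(M)}=\mu v .
\]
These two displayed conditions define a $k$-subspace of $L_i$ which is stable under $\operatorname{Gal}(L_i/\wL)$. It is therefore spanned by eigenvectors $x^{-u}\varphi$, with $u\in M_\Q$ and $\varphi\in\wL$. These $\varphi$ lie in $\cH_1$ and satisfy \eqref{e5.3}. The claim follows.

\medskip
Step 3. Let $\beta\ge0$. Let $\varphi_0,\ldots,\varphi_t$ be non-zero elements of $\cH_j$ such that $o_v(\varphi_i)\ge\pr{u_i}v-\beta\|v\|$ for all $v$, where $u_i\in M_\R$. Suppose that they form a minimal linearly dependent family over $k(M)$, so that $t\le q$. Write $\sum a_i\varphi_i=0$ with coprime $a_i\in k[M]$. Let $P$ be the set of all sums $u_i+w$, where $w$ is an exponent of $a_i$. We claim that
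\begin{equation}\label{e5.4}
P-P\subset q(c_1+2\beta)\,\cB .
\end{equation}

Fix $v$, and take $k_v,z$ as in Step 1. Let $y$ be the integral part of $\max\pr Pv-\min\pr Pv$. Consider the sums $\sum b_i\varphi_i$, where $b_i\in k_v[z^{\pm1}]$ involves only powers $z^e$ with $0\le e+\pr{u_i}v<y$. Every relation over $k_v[z^{\pm1}]$ is a multiple of $(a_i)$, and no non-zero multiple has its exponents in this range. So these sums form a $k_v$-space of dimension $(t+1)y$.

On this space $o_v\ge-\beta\|v\|$ and $o_{-v}\ge-y-\beta\|v\|$. Its elements are $k_v$-multiples of elements of $\cH_j$. By \eqref{e5.2}, the values of $o_v$ on its non-zero elements lie in an interval of length $y+(c_1+2\beta)\|v\|$. Now the $\varphi_i$ span a space of dimension $t$ over $k_v(z)$. In it, each quotient $\{o_v\ge\alpha\}/\{o_v\ge\alpha+1\}$ has dimension at most $t$ over $k_v$. Hence
\[
(t+1)y\le t\bigl(y+(c_1+2\beta)\|v\|+1\bigr).
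\]
It follows that $\pr wv\le q(c_1+2\beta)\|v\|+q+1$ for all $w\in P-P$. Every direction in $N_\R$ is a limit of directions of primitive vectors whose lengths tend to infinity. So the term $q+1$ may be dropped, and we get \eqref{e5.4}.

\medskip
Step 4. Choose a basis $\varphi_1,\ldots,\varphi_t$ of $H^0(W,-rK_W)$ as in Step 2, with vectors $u_1,\ldots,u_t$. Here $t\le q$. We will show that each $u_i$ is close to $M$. Put $c_2=q(c_1+2)$ and fix $u=u_i$.

For $\gamma\in\Gamma$, the element $\gamma\varphi_i$ satisfies \eqref{e5.3} with the vector $\gamma u$. Express it in the basis and apply Step 3. We find an index $j$ with $\gamma u-u_j\in M+c_2\cB$. At least $|\Gamma|/q$ elements $\gamma$ give the same $j$. Hence the set
\[
\Sigma=\{\gamma\in\Gamma:\ \gamma u-u\in M+2c_2\cB\}
\]
has at least $|\Gamma|/q$ elements. It is symmetric and contains $1$. Proper subgroups of $\Gamma$ have index at least $\ell>q$, so $\Sigma$ generates $\Gamma$. Every element of $\Gamma$ is a product of at most $3q$ elements of $\Sigma$; otherwise a shortest word would give $q+1$ disjoint translates of $\Sigma$.

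Thus $\gamma u-u\in z_\gamma+6qc_2\cB$ for some $z_\gamma\in M$. The element $z_{\gamma\gamma'}-z_\gamma-\gamma z_{\gamma'}$ lies in $M\cap18qc_2\cB=\{0\}$. Since $H^1(\Gamma,M)=0$, there is $w\in M$ with $z_\gamma=\gamma w-w$. Averaging over $\Gamma$ gives $u-w\in6qc_2\cB$. Put $\beta=6qc_2+1$. Then $x^{-w}\varphi_i$ lies in the $\Gamma$-stable $k$-space
\[
\mathcal V=\{\varphi\in\cH_1:\ o_v(\varphi)\ge-\beta\|v\|\text{ for all }v\}.
\]
So $\mathcal V$ spans $H^0(W,-rK_W)$ over $k(M)$.

\medskip
Step 5. Apply Step 3, with all $u_i=0$, to a minimal relation among elements of $\mathcal V$, or among products of two such elements. Since $M\cap q(c_1+4\beta)\cB=\{0\}$, the set $P$ is a single point. Thus the relation has coefficients in $k$, up to a common monomial.

Hence $H^0(W,-rK_W)=\mathcal V\otimes_kk(M)$, and the space of quadrics containing $W$ is defined over $k$. By Theorem \ref{t3.3}(i), $W=W_0\times_kk(M)$. The field $k_1=k(W_0)$ is generated over $k$ by the ratios of elements of $\mathcal V$. It is $\Gamma$-stable, and $\wL=k_1(M)$.

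The group $C_p$ acts $k$-linearly on $\mathcal V$, and $C_\ell$ permutes its eigenspaces. The orbits of $C_\ell$ on the non-trivial characters of $C_p$ have $\ell>q\ge\dim_k\mathcal V$ elements. So $C_p$ acts trivially on $\mathcal V$, and $k_1$ is a coefficient field.

\medskip
Step 6. It remains to bound $P(\Phi)$. From now on $b(E)$ is taken with respect to $k_1$. Let $\varphi_1,\ldots,\varphi_t$ be a $k$-basis of $\mathcal V$. Put $y_i=\varphi_i/\varphi_1$ and $\rho(E)=\max_i(-\ord_Ey_i)\ge0$. Then
\begin{equation}\label{e5.5}
A_{\sigma_{\varphi_1}}(E)=\min_iA_{\sigma_{\varphi_i}}(E)+\rho(E)/\lambda .
\end{equation}
Choose a transcendence basis of $k_1/k$ among the $y_i$, and let $\omega_1$ be the product of their differentials and $\omega_k$. If $E$ is trivial on $k$ and non-trivial on $k_1$, then $A_{\omega_1}(E|_{k_1})\ge1-2d\rho(E)$.

Let $\alpha\le1$ be the largest number with $\alpha s(\Phi)\le1/2$. Let $u$ be a vertex of $P(\Phi)$, take $c_u$ from Lemma \ref{l4.3}, and put $\tau=(c_u/\Phi)^\alpha\,\omega_T\wedge\omega_1$. Then
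\[
A_\tau(E)\ge A_{\omega_1}(E|_{k_1})+b(E)/2+\alpha h(u,v(E)).
\]
For $E\in\cD$ this gives $A_\tau(E)\ge1-2d\rho(E)$, unless $E$ is a prime divisor of $T_{k_1}$. In that case $A_\tau(E)=1-\alpha\ord_E\Phi\ge1-\delta(E)$.

Put $y=1/(2d\lambda+1)$ and $\sigma=\sigma_{\varphi_1}^{1-y}\tau^y$. By \eqref{e5.5}, the terms involving $\rho$ cancel. We obtain $A_\sigma(E)\ge1-2\delta(E)$ for $E\in\cD$, and
\[
\sigma(v)\ge-\beta\|v\|+y\alpha h(u,v).
\]
By \eqref{e5.1} and \eqref{e2.1}, we have $y\alpha|\pr uv|\le(c_0+2\beta)\|v\|$. So $\alpha P(\Phi)\subset c_3\cB$, where $c_3=(c_0+2\beta)/y$. Then $\alpha s(\Phi)\le2c_3s(\cB)<1/2$, which forces $\alpha=1$.
\end{proof}

\section{Applications to invariant fields}

\begin{defn}
A pair of type $(d,\epsilon)$ consists of a smooth projective variety $S$, a surjective morphism $S\to X$, and a big $\Q$-divisor $\Delta$ with simple normal crossing support, such that

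(i) the general fibre is rationally connected of dimension at most $d$;

(ii) the coefficients of $\Delta$ lie in $[0,1)$, and those of the components dominating $X$ are at most $1-\epsilon$;

(iii) $K_S+\Delta$ is pseudo-effective on the generic fibre, but not on $S$.
\end{defn}

Given a coefficient field $k$ for $\C(S)$ and a $\Q$-divisor $C$ on $S$, we write $F_C$ for a $\Q$-function with $\ord_DF_C=\ord_DC$ for all prime divisors $D$ of $T_k$.

\begin{theorem}\label{t6.2}
For all $d$, $\epsilon$ and $s_0>0$ there is $\Lambda$ with the following property. Let $M$ be $\Lambda$-deep, and let $(S,\Delta)$ be a pair of type $(d,\epsilon)$. Then $\C(S)$ has a coefficient field $k$ such that every prime divisor of $T_k$ lies over a prime divisor of $S$, and $s(F_\Delta)\le s_0$.
\end{theorem}

\begin{proof}
We use induction on $d$, and take $\Lambda\ge\max\{16/\epsilon,8/s_0\}$. If $S\to X$ is birational, put $Y=S$, $t=0$, $k_1=\C$, $F_0=1$, and go to Step 4. Otherwise take $t$, $g:Y\to Z$ and $D$ from Theorem \ref{t3.1}. Since $K_S+t\Delta$ is not pseudo-effective, neither is $D$.

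\medskip
Step 1. Apply Theorem \ref{t3.2} to $(Y,t\Delta_Y)$, and write $\pi^*D=K_{S'}+B+J$. We may assume that $B$ and the $\pi$-exceptional divisors together have simple normal crossing support. The coefficients of $B$ are less than $1$, and $\pi_*B\ge0$. By Theorem \ref{t3.3}(ii), the components dominating $X$ have coefficients at most $1-\epsilon'$.

Define $B'$ by raising to $1/2$ each coefficient of $B$ which belongs to a $\pi$-exceptional divisor and is less than $1/2$. Let $A_0$ be a small ample $\Q$-divisor. Put $j=4\dim S'$. For a large and divisible $i$, choose general members $A_1,\ldots,A_j$ of $|i(J+A_0)|$. Put
\[
A=(A_1+\cdots+A_j)/ij,\qquad\Delta'=B'+A .
\]
Then $K_{S'}+\Delta'\sim_\Q\pi^*D+(B'-B)+A_0$, where $B'-B$ is effective and exceptional. This divisor is pseudo-effective over $X$. It is not pseudo-effective if $A_0$ is small. Thus $(S',\Delta')$ has type $(d-1,\epsilon')$.

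Let $s'<1/2$ be a small positive number, to be chosen in terms of $d,\epsilon,s_0$. For large $\Lambda$, the induction hypothesis gives a coefficient field $k$ for $\C(Z)$ with $s(F_{\Delta'})\le s'$. Every prime divisor of $T_k$ lies over a divisor of $S'$, and the coefficient of that divisor in $\Delta'$ is at most $s'<1/2$. So this divisor is not $\pi$-exceptional. This is condition (b) of Section 5 for $(Y,t\Delta_Y)$. Condition (a) holds by Theorem \ref{t3.1}.

\medskip
Step 2. We verify (c) and (d). Choose a $\Q$-form $\eta_0$ with $\dv\eta_0+t\Delta_Y=g^*D$. Choose $F_{\pi^*D}$ to be $\Gamma$-invariant. Then $\eta=\eta_0/F_{\pi^*D}$ satisfies (c).

Fix a primitive $v\in N$. Put $\width(F)=-\ord_vF-\ord_{-v}F$. For a $\Q$-polynomial this is the width of $P(F)$ in the direction $v$. For a $\Q$-divisor $C$ on $S'$, put
\[
w(C)=\ord_vC+\ord_{-v}C+\width(F_C).
\]
The function $w$ is additive, vanishes on principal divisors, and is non-negative on effective divisors. In particular $w(A_0)\ge0$.

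Write $K_{S'}=\dv\omega'$ with $\omega'=\varphi\,\omega_T\wedge\omega_k$. We may take $F_{K_{S'}}=\varphi$, and we have $A_{\omega'}(v)=\ord_v\varphi$. The valuation $v$ is unramified over $\C(Z)$. So Theorem \ref{t3.2} and \eqref{e3.1} give $\eta_0(v)=\ord_v\varphi+\ord_vJ$. Therefore
\[
\eta(v)+\eta(-v)=\width(F_B)+w(J).
\]
The centre of each of $\pm v$ lies on at most $\dim S'$ of the divisors $A_1,\ldots,A_j$. So for at least half of them we have $\width(F_{A_\mu})=w(A_\mu)\ge i\,w(J)$. Hence $w(J)\le2\width(F_A)$. Since $0\le B\le B'$ along $T_k$, we get $\eta(v)+\eta(-v)\le2\width(F_{\Delta'})$.

Put $P=P(F_{\Delta'})$. The set $P-P$ is $\Gamma$-stable. Let $\cB$ be the sum of $2(P-P)$ and a small $\Gamma$-stable ball. Then (d) holds, and $s(\cB)\le3s'$.

\medskip
Step 3. If $3s'<1/c$ and $\Lambda>c$, Theorem \ref{t5.1} gives a coefficient field $k_1\supset k$ for $\C(S)$. Let $F_0$ be the $\Q$-polynomial of Lemma \ref{l4.4} for $(Y,t\Delta_Y)$ and $k_1$.

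The prime divisors of $T_{k_1}$ which are trivial on $k(M)$ are divisors of $W$. They contribute the factor $\Phi$ to $F_0$. Any other prime divisor $E$ of $T_{k_1}$ is unramified over a prime divisor $\nu$ of $T_k$. By Theorem \ref{t3.2}, we have $a(E)\ge1-\ord_\nu\Delta'$. Thus $F_0$ divides $\Phi F_{\Delta'}$, and
\[
P(F_0)-P(F_0)\subset(2c+1)\cB .
\]
We choose $s'$ so small that this gives $s(F_0)\le\min\{\epsilon/4,s_0/2\}$.

\medskip
Step 4. We apply Lemma \ref{l4.4} to $(Y,t\Delta_Y)$ twice, each time with the remark which follows it.

Suppose that some prime divisor of $T_{k_1}$ does not lie over a divisor of $Y$. Let $F_1$ be the equation of its $C_p$-orbit, so that $s(F_1)\ge1$. The lemma shows that $K_Y+t\Delta_Y$ is pseudo-effective, which is false. So all prime divisors of $T_{k_1}$ lie over divisors of $Y$, and hence over divisors of $S$. In particular we may take $F_0=F_\Delta^t$.

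If $t\ge1/2$, then $s(F_\Delta)\le2s(F_0)\le s_0$. Suppose that $t<1/2$ and $s(F_\Delta)>s_0$. Take $F_1=F_\Delta^{1/2}$. By Theorem \ref{t3.1}(ii), the form $\Xi$ satisfies $A_\Xi(E)\ge e(E)(1-\ord_C\Delta)$ whenever $E$ lies over a prime divisor $C$ of $S$. So $K_S+\Delta$ is pseudo-effective, a contradiction. Thus $k_1$ is the required field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
Take $\Lambda$ from Theorem \ref{t6.2} for $(d,\epsilon,s_0)=(m,1/2,1/4)$. By Theorem \ref{t2.2} there is a $\Lambda$-deep lattice $M$. Let $L=K'(t)$ be rationally connected over $K$, of transcendence degree $d\le m$. Suppose that $K\not\subset K'$.

Let $Y'$ be a smooth projective model of $K'$. Let $S$ be a smooth projective model of $L$ with morphisms to $X$ and to $Y'\times\PP^1$. Let $H$ be the pull-back to $S$ of a very ample divisor of $Y'$, and let $H_1,\ldots,H_{2d+2}$ be general members of $|H|$. Put
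\[
\Delta=\tfrac12(H_1+\cdots+H_{2d+2})+A,
\]
where $A$ is a small multiple of a general very ample divisor.

Since $KK'\ne K'$, the field $L$ is algebraic over $KK'$. So $H$ is nef and big on the generic fibre $F$ of $S\to X$. By Kawamata--Viehweg vanishing, $h^0(K_F+jH)$ is a non-zero polynomial of degree $d$ in $j\ge1$. It cannot vanish for all $j\le d+1$. Hence $K_S+\Delta$ is pseudo-effective on $F$. On the other hand, $K_S+\Delta$ has negative degree on the general fibre $\PP^1$ of $S\to Y'$. So $(S,\Delta)$ has type $(m,1/2)$.

Let $k$ be the coefficient field given by Theorem \ref{t6.2}. It has transcendence degree $d$ over $\C$. Since $s(F_\Delta)<1/2$, no prime divisor of $T_k$ lies over a component of any $H_i$. So a function $\varphi_i\in K'$ with divisor $H_i-H_1$ is a unit of $k[M]$. Being $C_p$-invariant, it lies in $k$. But the $\varphi_i$ generate a field of transcendence degree $\min\{2d+1,\dim Y'\}$, and $\dim Y'=n+d-1>d$. This is a contradiction.
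\end{proof}

\begin{coro}\label{c6.3}
Let $K$ and $m$ be as in Theorem \ref{t1.4}.

{\rm (i)} No rationally connected extension of $K$ of transcendence degree at most $m$ is rational over $\C$.

{\rm (ii)} If $K(t_1,\ldots,t_m)=K'(y_1,\ldots,y_m)$ is a rational function field of $m$ variables over a field $K'\supset\C$, then $K'=K$. In particular, every $\C$-automorphism of $K(t_1,\ldots,t_m)$ preserves $K$.
\end{coro}

\begin{proof}
Let $L$ be an extension as in (i), and suppose that $L=K'(y_1,\ldots,y_j)$ is a rational function field. By Theorem \ref{t1.4}, $K$ lies in each of the $j$ subfields obtained by omitting one variable. Hence $K\subset K'$. For (i), take $K'=\C$. For (ii), note that $K'$ is then algebraic over $K$, and that $K$ is algebraically closed in $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}]
Take the lattice $M$ of Theorem \ref{t1.4} for $m+1$. Since $M_\Q\oplus\Q\simeq\Q[\Gamma/C_\ell]$, we may embed $M\oplus\Z$ in the permutation lattice $\Z[\Gamma/C_\ell]=\Z^p$ with finite index. Let $G_0\subset(\C^\times)^p$ be the finite group of diagonal matrices on which all characters in $M\oplus\Z$ are trivial. Then $G=G_0\rtimes\Gamma$ acts faithfully on $V=\C^p$ by monomial matrices, and
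\[
\C(V)^G=\C(M\oplus\Z)^\Gamma=K(t_0).
\]
The Sylow subgroups of $\Gamma$ are cyclic, so (i) follows from Theorem \ref{t1.2}(ii).

Suppose that $(V/G)\times Y$ is rational and $\dim Y\le m$. Then $Y$ is unirational. So the function field of the product is a rationally connected extension of $K$ of transcendence degree at most $m+1$. This contradicts Corollary \ref{c6.3}(i).
\end{proof}

\begin{remark}
For a fixed lattice, the conclusion of Theorem \ref{t1.4} fails when $m\ge p$. Indeed, $\C(M\oplus\Z^p)^\Gamma=K(t_1,\ldots,t_p)$ by \cite[Theorem 5.1]{Ka2}. An equivariant embedding $\iota:M\to\Z^p$ gives the automorphism $(u,w)\mapsto(u,w+\iota(u))$ of $M\oplus\Z^p$, and the induced automorphism of this field moves $K$. So a different argument is needed to decide whether the fields in Theorem \ref{t1.3} are stably rational.
\end{remark}

\end{document}
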